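\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Unique continuation from sets of positive measure for the cubic Schr\"odinger equation. Riccati equations and a nonlinear F.~and M.~Riesz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the zero sets of solutions to the one-dimensional cubic nonlinear Schr\"odinger equation, focusing or defocusing. We show that, at almost every time, a solution in a space-time rectangle either vanishes identically or is nonzero almost everywhere. No boundary condition, smallness, or analyticity is assumed. In particular, the zero set of every nontrivial finite-energy solution on the line, and of every nontrivial $L^2$ solution on the circle, has measure zero. The proof uses the ZS-AKNS system, and also yields an F.~and M.~Riesz theorem for its scattering map. We show by example that the result fails for linear Schr\"odinger equations with small, smooth, complex time-dependent potentials.
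\end{abstract}

\section{Introduction}

This paper concerns unique continuation for the cubic nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
 iu_t+u_{xx}=2\mu|u|^2u,\qquad \mu=\pm1 .
\end{equation}
We use scattering theory to answer the following question: can a nontrivial solution vanish on a set of positive space-time measure? In hydrodynamic terms \cite{CDS}, we ask whether the vacuum, where the Madelung velocity is undefined, is a null set. The same question arises when one tries to observe a large solution from a measurable set.

For the free equation with $L^2$ data the answer comes from function theory. The time frequencies of a solution lie in a half-line, so the solution is the boundary value of a function analytic in a half-plane of complex times. By the theorems of F.~and M.~Riesz and of Luzin and Privalov, a nonzero function of this kind cannot vanish on a set of positive measure. For \eqref{nls} the argument breaks down, since the nonlinearity contains $\overline u$ and creates time frequencies of both signs.

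Our substitute comes from the ZS-AKNS system \cite{ZS,AKNS}
\begin{equation}\label{zs}
 \Psi'=\frac{iz}{2}\begin{pmatrix}1&0\\0&-1\end{pmatrix}\Psi
 +\begin{pmatrix}0&u\\ v&0\end{pmatrix}\Psi,
 \qquad v:=\mu\overline u .
\end{equation}
For $u\in X:=L^1(\R)\cap L^2(\R)$ and real $z$, the Jost solutions $\Psi_\pm$, normalized at $\pm\infty$, are related by
\[
 \Psi_+=\Psi_-\begin{pmatrix}a&\mu\overline b\\ b&\overline a\end{pmatrix},
\]
and $r=b/a$ is the reflection coefficient. For $\mu=1$, Frayer, Hryniv, Mykytyuk, and Perry \cite{FHMP} proved that $u\mapsto r$ is a bijection of $X$ onto the set of Fourier transforms $r$ of elements of $X$ with $\|r\|_\infty<1$. Potentials for which $r$ vanishes on a half-line thus form a nonlinear analogue of a Hardy space. We shall see that they retain its uniqueness property, and that the same mechanism governs the time dependence of solutions to \eqref{nls}.

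To state the results, let $I$ and $J$ be open intervals. By a \emph{Kato solution} on $I\times J$ we mean a distributional solution of \eqref{nls} with
\[
 u\in L^6_\loc(I\times J),\qquad u_x\in L^2_\loc(I\times J).
\]
Nothing is assumed at the boundary or at infinity. For every $x_0\in J$, such a solution has traces $u(\cdot,x_0)$ and $u_x(\cdot,x_0)$ in $L^2_\loc(I)$ (Lemma~\ref{lem.reg}). Our main result is:

\begin{theorem}\label{thm.main}
Let $u$ be a Kato solution on $I\times J$.
\begin{enumerate}
\item[(i)] For almost every $t\in I$, either $u(t,\cdot)$ vanishes identically on $J$, or $u(t,x)\ne0$ for almost every $x\in J$.
\item[(ii)] Let $x_0\in J$. For almost every $t$ such that $u(t,x_0)=u_x(t,x_0)=0$, the function $u(t,\cdot)$ vanishes identically on $J$.
\end{enumerate}
\end{theorem}

Now consider the usual global solutions with $L^2$ data on the line \cite{LP} or on $\T=\R/2\pi\Z$ \cite{Bou}. Conservation of mass excludes the first alternative, and we obtain:

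\begin{corollary}\label{cor.zero}
Let $u_0$ be a nonzero element of $H^{1/2}(\R)$, of $L^2(\R,(1+x^2)dx)$, or of $L^2(\T)$. Then the solution of \eqref{nls} with $u(0)=u_0$ is nonzero for almost every $(t,x)$.
\end{corollary}

\begin{corollary}\label{cor.obs}
Let $Z\subset[0,T]\times\T$ have positive measure and let $M>0$. There is a constant $C$ such that every solution of \eqref{nls} with $\|u_0\|_{H^1(\T)}\le M$ satisfies
$\|u_0\|_{L^2(\T)}\le C\|u\|_{L^2(Z)}$.
\end{corollary}

The corresponding statement for the scattering map is a nonlinear F.~and M.~Riesz theorem.

\begin{theorem}\label{thm.riesz}
Let $\mu=\pm1$ and let $u\in X$ be nonzero. If $b$ vanishes on a half-line, then $\log|u|\in L^1_\loc(\R)$. In particular, $u\neq0$ almost everywhere.
\end{theorem}

Unique continuation for \eqref{nls} is usually proved by regarding $|u|^2$ as a potential and using only the inequality $|iu_t+u_{xx}|\le C|u|$. Our last result shows that Theorem~\ref{thm.main} cannot be reached in this way.

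\begin{theorem}\label{thm.ex}
For every $k$ and $\varepsilon>0$ there exist a complex-valued $V\in C_0^\infty(\R^2)$ with $\|V\|_{C^k}<\varepsilon$, a compact set $E\subset\R$ of positive measure, and a solution $u\in\bigcap_mC^\infty(\R;H^m(\R))$ of
\[
 iu_t+u_{xx}=Vu
\]
such that $u=0$ on $E\times[-1,1]$, while $u(t,\cdot)\not\equiv0$ for every $t$.
\end{theorem}

\begin{remark}
Our proof needs $u_x$ to be a function, so Corollary~\ref{cor.zero} does not cover all $u_0\in L^2(\R)$. We also make no claim about the set where two nonzero solutions agree.
\end{remark}

In the proof of Theorem~\ref{thm.main}, we attach to each time $t$ the reflection coefficients of the parts of $u(t,\cdot)$ just to the right and left of $x_0$. Their Borel transforms in the square of the spectral parameter extend the Cauchy data to a half-plane $\{y+it:y>0\}$. The extension is not analytic, but it solves a $\overline\partial$-equation whose nonlinear terms are \emph{convolutions along the normals to the boundary}. Positive harmonic functions are subadditive along these normals. Hence the outer functions used in the classical proof of the Riesz theorem are submultiplicative weights for the nonlinear terms, however irregular the zero set may be. The resulting estimate makes the reflection coefficients exponentially small, and local uniqueness in the inverse problem finishes the proof.

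Unique continuation for \eqref{nls} has a large literature. Open sets are treated by Carleman estimates; see Saut and Scheurer \cite{SS}. Zhang \cite{Zh} used inverse scattering to show that a nonzero solution cannot vanish on the same half-line at two times. This was extended to general nonlinearities by Kenig, Ponce, and Vega \cite{KPV2} and Ionescu and Kenig \cite{IK}; see also \cite{EKPV}, and \cite{KR} for discrete sets. Recent results for open sets in higher dimensions rely on Gevrey or analytic regularity in time \cite{FLL,LL}. For space-time sets of positive measure, the closest work is that of Burq and Zhu \cite{BZ}. They proved observability on $\T$ for the linear equation with a time-independent potential, using analytic continuation in time and the Luzin--Privalov theorem. Niu, Wang, and Xiang \cite{NWX} treated linear dispersive equations on $\T$ and obtained controllability of KdV near constant states. Corollary~\ref{cor.obs} is a nonlinear counterpart of these results for large data.

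The passage from a Riccati equation to a convolution equation is the idea behind Simon's $A$-equation \cite{Si} (see \cite{GS} for Dirac systems), and it is also used in exact WKB analysis \cite{Ni}. The $A$-equation is hyperbolic, whereas our equations are elliptic. The use of outer functions as weights goes back to Carleman.

The following examples illustrate the statements.

\begin{example}
Corollary~\ref{cor.zero} applies to all nonzero compactly supported $L^2$ data, such as the discontinuous and logarithmically singular potentials considered in \cite{FHMP}. Theorem~\ref{thm.main} also applies to solutions that do not decay. The black soliton $e^{-2it}\tanh x$ vanishes on the line $x=0$, so both Cauchy data are needed in part (ii).
\end{example}

\begin{example}
For $\mu=-1$ and $u=\operatorname{sech}x$ one has $b=0$, but $\log|u|/(1+x^2)$ is not integrable on $\R$. Thus Theorem~\ref{thm.riesz} cannot be stated with the global logarithmic integral of the linear theory.
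\end{example}

In \S\ref{sec.pre} we introduce the Borel transform and prove the basic weighted estimate. In \S\ref{sec.ric} we study the Riccati equation and derive the convolution equations. Theorems~\ref{thm.main} and~\ref{thm.riesz} and the corollaries are proved in \S\ref{sec.uc}, and Theorem~\ref{thm.ex} in \S\ref{sec.ex}. An appendix contains two elementary lemmas.

\section{Preliminaries}\label{sec.pre}

\subsection{Notation and traces}

We write $\|\cdot\|_q$ for $L^q$ norms and set
\[
 L:=i\partial_t+\partial_x^2,\qquad
 (L^{-1}F)(t):=-i\int_0^te^{i(t-s)\partial_x^2}F(s)\,ds .
\]
The symbol $*$ always denotes convolution in the variable $y>0$,
\[
 (F*G)(y):=\int_0^yF(\eta)G(y-\eta)\,d\eta .
\]

\begin{lemma}\label{lem.reg}
Let $u$ be a Kato solution, $\phi\in C_0^\infty(I\times J)$, and $U=\phi u$. Then $U\in C_tH_x^{1/2}\cap L^6_tL^\infty_x$ and $U,U_x\in C_xL^2_t$. The mollifications of $U$ converge to $U$ in $C_tH^{1/2}_x$ and, together with their $x$-derivatives, in $C_xL^2_t$.
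\end{lemma}

\begin{proof}
The function $F=LU$ is in $L^2(\R^2)$ and has compact support. After a translation in time, $U=L^{-1}F$. We use the smoothing estimates \cite[\S2]{KPV1}
\[
 \sup_t\bigl\||\partial_x|^{1/2}L^{-1}F\bigr\|_{L^2_x}
 +\sup_x\|\partial_xL^{-1}F\|_{L^2_t}\le C\|F\|_{L^1_xL^2_t}.
\]
Applied to differences of mollifications of $U$, they give all the assertions about continuity and convergence. Finally, $\|U(t)\|_\infty^6\le9\|U(t)\|_4^4\|U_x(t)\|_2^2$ and $H^{1/2}\subset L^4$.
\end{proof}

\subsection{The Borel transform}

Let $\Sigma:=\{\lambda\ne0:|\arg\lambda|\le3\pi/4\}$, and suppose that $f$ is analytic near $\Sigma$ with $|f(\lambda)|\le M|\lambda|^{-s}$ on $\Sigma$. Define
\[
 \check f(y):=\frac1{2\pi i}\int_{\Gamma_\rho}e^{\lambda y}f(\lambda)\,d\lambda ,
\]
where $\Gamma_\rho$ is the boundary of $\Sigma\cap\{|\lambda|\ge\rho\}$, oriented upwards. This function is independent of $\rho>0$ and analytic for $|\arg y|<\pi/4$. Taking $\rho=1/|y|$ gives
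\begin{equation}\label{borel}
 |\check f(y)|\le C_sM|y|^{s-1},\qquad|\arg y|\le\pi/6 .
\end{equation}
Multiplication of $f$ by $\lambda$ corresponds to $\partial_y$. If $s>0$, Fubini's theorem and Cauchy's formula show that
\begin{equation}\label{laplace}
 f(\lambda)=\int_0^\infty e^{-\lambda y}\check f(y)\,dy,\qquad\lambda>0 .
\end{equation}
Hence, if two such functions have transforms $F$ and $G$, their product has transform $F*G$. The substitution $\eta=\theta y$ in the convolution shows that
\begin{equation}\label{euler}
 y\,\partial_y(F*G)=F*G+(yF')*G+F*(yG').
\end{equation}

\subsection{Subadditive weights}

In this subsection $z=y+it$ and $D:=\partial_y+i\partial_t=2\partial_{\overline z}$. Let $\varphi$ be measurable and supported in $[-1,1]$, with $0\le\varphi\le\tau$ for some $\tau<\infty$. For $y>0$ put
\[
 H(z):=\frac1\pi\int\Bigl(\frac1{z-is}-\frac z4\Bigr)\varphi(s)\,ds,\qquad w:=e^H,
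\]
so that $|w|=e^h$ with
\[
 h(t,y)=\frac y\pi\int\Bigl(\frac1{y^2+(t-s)^2}-\frac14\Bigr)\varphi(s)\,ds .
\]
Then $h\le\tau$, and $w$ has boundary values of modulus $e^\varphi$ almost everywhere. On the rectangle
\[
 \Pi:=\{|t|<4,\ 0<y<4\}
\]
we have $|h|\le\tau$ and $|H'|\le2\tau/y$. It is also immediate that
\begin{equation}\label{hbounds}
 h\le0\ \text{ if }|t|\ge3\text{ or }y\ge2,\qquad
 h\ge\frac y{40}\int\varphi\ \text{ if }|t|\le\tfrac14\text{ and }y\le1 .
\end{equation}
The decisive property is that $h(t,y)/y$ is nonincreasing in $y$. It implies $h(t,y)\le h(t,\eta)+h(t,y-\eta)$ for $0<\eta<y$, and therefore
\begin{equation}\label{submult}
 e^h\,|F*G|\le(e^h|F|)*(e^h|G|).
\end{equation}

In the next lemma, norms are taken over $(-4,4)$ and functions on $\Pi$ are extended by zero to $y\le0$.

\begin{lemma}\label{lem.weight}
Let $(\alpha,q)$ be $(0,6)$ or $(\frac12,2)$, and let $m\in L^6$, $f\in L^q$, $g\in L^{6/5}$. Suppose that $F$ is continuous on $\Pi$, that
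\[
 DF=f(t)\delta(y)+S\qquad\text{for }|t|<4,\ y<4,
\]
and that $|F|\le m(t)y^{-\alpha}$ and $e^h|S|\le g(t)y^{-\alpha}$ on $\Pi$. Put $n_F(t):=\sup_{0<y<4}y^\alpha e^h|F|$. Then
\[
 \|n_F\|_6+\sup_{|t|\le1,\ 1/2\le y\le1}e^h|F|
 \le C\bigl(\|m\|_6+\|e^\varphi f\|_q+\|g\|_{6/5}\bigr),
\]
where $C$ is an absolute constant, independent of $\varphi$ and $\tau$.
\end{lemma}

\begin{proof}
Fix $\chi\in C_0^\infty((-4,4)^2)$ equal to $1$ on $[-3,3]^2$. Outside this square, $e^h|F|\le my^{-\alpha}$ by \eqref{hbounds}. Since $1/(2\pi z)$ is a fundamental solution of $D$, for almost every $z\in\Pi$ we have
\[
 2\pi(\chi wF)(z)=\int\frac{(\chi w)(is)f(s)}{z-is}\,ds
 +\iint_\Pi\frac{(\chi wS+wFD\chi)(\eta+is)}{z-(\eta+is)}\,d\eta\,ds .
\]
To justify this formula, use $w(\cdot+\epsilon)$ in place of $w$ and let $\epsilon\downarrow0$.

The first integral is at most $Cy^{-1/q}\|e^\varphi f\|_q$ by H\"older's inequality. For $q=6$, its supremum over $y$ has $L^6$ norm at most $C\|e^\varphi f\|_6$, by the M.~Riesz and Hardy--Littlewood theorems \cite{Ga}. In the second integral, the numerator is bounded by $C(g+m)(s)\eta^{-\alpha}$. Splitting the range at $\eta=y/2$ gives
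\[
 \int_0^4\frac{\eta^{-\alpha}\,d\eta}{|z-(\eta+is)|}\le Cy^{-\alpha}\log\frac{16}{|t-s|}.
\]
The logarithm lies in $L^6$, so the second integral is at most $Cy^{-\alpha}\|g+m\|_{6/5}$. These bounds and the continuity of $F$ prove the lemma.
\end{proof}

\begin{remark}\label{rem.boot}
We shall apply the lemma to the weights generated by $\theta\varphi$, $0\le\theta\le1$. Since $h$ is bounded on $\Pi$, the norm $\|n_F\|_6$ is finite and continuous in $\theta$. If a continuous function $N\ge0$ on $[0,1]$ satisfies $N(0)\le A$ and $N\le A+BN^2$, with $A>0$ and $4AB<1$, then it never takes the value $2A$. Hence $N(1)\le A+BN(1)^2\le2A$.
\end{remark}

\section{The Riccati Equation}\label{sec.ric}

If $(\psi_1,\psi_2)^T$ solves \eqref{zs} and $\kappa=iz$, then $p=-\psi_1/\psi_2$ solves
\begin{equation}\label{ric}
 p_x=\kappa p-u+vp^2 .
\end{equation}
We first recall how $p$ detects the vanishing of $u$. We then compute its evolution under \eqref{nls} and pass to Borel transforms.

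\subsection{Local uniqueness}

The following is a special case of the local Borg--Marchenko theorem \cite{Si,GS}. The proof follows the method of Bennewitz \cite{Be}.

\begin{lemma}\label{lem.bm}
Let $u,v\in L^1(0,d)$. Suppose that for all large real $\kappa$ equation \eqref{ric} has a solution on $[0,d]$ with $|p|\le1$ and $|p(0,\kappa)|\le Ce^{-d\kappa}$. Then $u=0$ almost everywhere on $(0,d)$.
\end{lemma}

\begin{proof}
Let $f,g$ solve the Volterra system
\[
 f(x)=-\int_0^xe^{\kappa(x-s)}(ug)(s)\,ds,\qquad g(x)=1-\int_0^x(vf)(s)\,ds .
\]
For fixed $x$, the function $f$ is entire of exponential type in $\kappa$, is bounded for $\re\kappa\le0$, and tends to $0$ as $\kappa\to-\infty$. By \eqref{ric}, $(f-pg)'=(\kappa+vp)(f-pg)$. Thus $f-pg$ is bounded on $[0,d]$, uniformly as $\kappa\to+\infty$. Gronwall's inequality, applied to $g'=-vpg-v(f-pg)$, shows that $g$ and hence $f$ are bounded too. By the Phragm\'en--Lindel\"of principle in the two right quadrants and Liouville's theorem, $f\equiv0$. Therefore $g\equiv1$ and $u=0$.
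\end{proof}

\subsection{Local reflection coefficients}

For the rest of this section, $I$ is bounded and $u$ is a Kato solution in a neighborhood of $\overline I\times[-1,1]$ such that
\begin{equation}\label{small}
 \sup_{t\in I}\|u(t)\|_{L^1(-1,1)}<1/4 .
\end{equation}
This will be achieved by scaling. By Lemma~\ref{lem.reg},
\[
 m_0(t):=\|u(t)\|_{L^\infty(-1,1)}\in L^6(I),\qquad
 \beta(t):=\sum_\pm(|u|+|u_x|)(t,\pm1)\in L^2(I).
\]
For $\re\kappa>0$, let $p(t,x,\kappa)$ be the solution of \eqref{ric} on $[0,1]$ that vanishes at $x=1$:
\[
 p(t,x,\kappa)=\int_x^1e^{-\kappa(s-x)}(u-vp^2)(t,s)\,ds .
\]
By \eqref{small}, the right-hand side defines a contraction on the set $\{|p|\le1\}$. The solution is analytic in $\kappa$ and Lipschitz in $u(t)\in L^1$, hence continuous in $t$. Set $p_+(t,\kappa):=p(t,0,\kappa)$, and define $p_-$ in the same way from the reflected solution $u(t,-x)$. Then
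\begin{equation}\label{pbound}
 |p_\pm(t,\kappa)|\le\min\{1,\ 2m_0(t)/\re\kappa\}.
\end{equation}

\begin{proposition}\label{prop.time}
In the sense of distributions on $I$,
\begin{equation}\label{tric}
 (i\partial_t+\kappa^2)p_\pm=\kappa u\pm u_x+2uvp_\pm-(\kappa v\mp v_x)p_\pm^2+R_\pm ,
\end{equation}
where $u,v,u_x,v_x$ are evaluated at $x=0$, and $R_\pm$ are analytic in $\kappa$ with
\[
 |R_\pm(t,\kappa)|\le2(1+|\kappa|)\beta(t)e^{-\re\kappa}.
\]
\end{proposition}

\begin{proof}
First let $u$ be any smooth function satisfying \eqref{small}, and put
\[
 \mathcal B:=-\kappa p_x+u_x+2uvp+v_xp^2,\qquad R:=ip_t-\mathcal B .
\]
Using \eqref{ric} and its derivatives, we find
\begin{align*}
 (\partial_x-\kappa-2vp)\,ip_t&=-iu_t+iv_tp^2,\\
 (\partial_x-\kappa-2vp)\,\mathcal B&=u_{xx}-2u^2v+(v_{xx}-2uv^2)p^2 .
\end{align*}
Hence, with $\mathcal E:=Lu-2u^2v$,
\[
 R_x=(\kappa+2vp)R-\mathcal E-\mu\overline{\mathcal E}p^2,\qquad
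 R(t,1)=-(\kappa u+u_x)(t,1).
\]
Apply this to the mollifications of the given solution. They converge in $L^6_\loc$, so $\mathcal E\to0$ in $L^2$. By Lemma~\ref{lem.reg}, their Cauchy data at $x=0,1$ converge in $L^2(I)$ and the functions $p$ converge uniformly. Solving for $R(t,0)$ and passing to the limit, we obtain \eqref{tric} with
\[
 R_+=-(\kappa u+u_x)(t,1)\exp\Bigl(-\kappa-2\int_0^1vp\,dx\Bigr).
\]
Reflection gives the equation for $p_-$.
\end{proof}

\subsection{The convolution equations}

Equations \eqref{tric} contain odd powers of $\kappa$, which disappear when the two sides are combined. For $\lambda\in\Sigma$ put $\kappa=\sqrt\lambda$, so that $\re\kappa\ge|\kappa|/3$, and define
\[
 \phi_0:=\frac{p_++p_-}{2\kappa},\qquad\phi_1:=\frac{p_+-p_-}2,\qquad
 P:=\check\phi_0,\qquad Q:=\check\phi_1 .
\]
The functions $P(t,y)$ and $Q(t,y)$ are continuous for $y>0$. By \eqref{borel} and \eqref{pbound}, there is a constant multiple $m\ge m_0$ of $m_0$ such that
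\begin{equation}\label{apriori}
 |P(t,y)|\le m(t),\qquad|Q(t,y)|\le m(t)|y|^{-1/2},\qquad|\arg y|\le\pi/6 .
\end{equation}

\begin{proposition}\label{prop.conv}
Extend $P$ and $Q$ by zero to $y\le0$. Then on $I\times\R$
\[
 DP=u\,\delta(y)+S_0,\qquad DQ=u_x\,\delta(y)+S_1,
\]
where $S_0$ and $S_1$ vanish for $y<0$ and, for $y>0$,
\begin{align*}
 S_0&=2uvP-v\,\partial_y(P*P)-v\,Q*Q+2v_x\,P*Q+e_0,\\
 S_1&=2uvQ-2v\,\partial_y(P*Q)+v_x\,\partial_y(P*P)+v_x\,Q*Q+e_1 .
\end{align*}
Here $u,v,u_x,v_x$ are evaluated at $(t,0)$, and
\begin{equation}\label{err}
 |e_j(t,y)|\le C\beta(t)e^{-1/(40y)},\qquad0<y\le1 .
\end{equation}
\end{proposition}

\begin{proof}
Substitute $p_\pm=\kappa\phi_0\pm\phi_1$ in \eqref{tric} and take the sum and difference:
\begin{align*}
 (i\partial_t+\lambda)\phi_0&=u+2uv\phi_0-v(\lambda\phi_0^2+\phi_1^2)+2v_x\phi_0\phi_1+\rho_0,\\
 (i\partial_t+\lambda)\phi_1&=u_x+2uv\phi_1-2v\lambda\phi_0\phi_1+v_x(\lambda\phi_0^2+\phi_1^2)+\rho_1 .
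\end{align*}
Here $\rho_0=(R_++R_-)/2\kappa$ and $\rho_1=(R_+-R_-)/2$. Apart from $u$ and $u_x$, every term on the right is bounded on $\Sigma$ by an integrable function of $t$ times $|\lambda|^{-s}$ for some $s\ge1/2$. After testing against a function of $t$, these identities are, by \eqref{laplace}, the Laplace transforms of the stated equations with $e_j=\check\rho_j$. The equations follow from the uniqueness of the Laplace transform.

To prove \eqref{err}, integrate over $\Gamma_\rho$ with $\rho=(6y)^{-2}$. On this contour $|\rho_j|\le C\beta|\kappa|e^{-|\kappa|/3}$. On the arc, $\re(\lambda y)-|\kappa|/3\le-1/(36y)$. On the rays, $|e^{\lambda y}|\le1$ and $|\kappa|/3\ge1/(18y)$. The remaining powers of $1/y$ are absorbed by replacing $36$ with $40$.
\end{proof}

\section{Unique Continuation}\label{sec.uc}

\subsection{The scattering map}

We begin with Theorem~\ref{thm.riesz}, which shows the method in its simplest form.

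\begin{proof}[Proof of Theorem~\ref{thm.riesz}]
Replacing $u(x)$ by $u(-x)$ if necessary, we may assume that $b(z)=0$ for all large positive $z$. Multiply the second columns of $\Psi_+$ and $\Psi_-$ by $e^{izx/2}$. By their Volterra equations (see \cite[\S3]{FHMP}; the sign of $\mu$ plays no role), the resulting vectors are analytic for $\im z<0$ and $\im z>0$ respectively, are continuous up to $\R$, and tend to $(0,1)^T$ uniformly in $x$ as $|z|\to\infty$. They are proportional where $b=0$.

Thus, for some $R$, the associated solutions of \eqref{ric} with $\kappa=iz$ join to form a single function $p(x,z)$, analytic in $\{|z|>R\}\setminus(-\infty,-R]$, with $|p|\le1$. Integrating \eqref{ric} from $\pm\infty$ gives $|p|\le2\|u\|_2|\im z|^{-1/2}$. The domain of $p$ contains $2R+\Sigma$, so the Phragm\'en--Lindel\"of principle yields
\[
 |p(x,2R+\lambda)|\le C\|u\|_2|\lambda|^{-1/2},\qquad\lambda\in\Sigma .
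\]

Suppose that $\log|u|$ is not integrable in any neighborhood of some point, which we may take to be $0$. For small $r>0$ set
\[
 \tilde u(x):=re^{-2iRrx}u(rx),\qquad
 \tilde p(x,\lambda):=e^{-2iRrx}p(rx,2R+\lambda/r),
\]
and let $\tilde v:=\mu\overline{\tilde u}$ and $\varepsilon:=\|\tilde u\|_2=r^{1/2}\|u\|_2$. Then
\[
 (i\partial_x+\lambda)\tilde p=-i\tilde u+i\tilde v\tilde p^2,\qquad
 |\tilde p|\le C\varepsilon|\lambda|^{-1/2}.
\]
With $x$ in the role of $t$, the Borel transform $U$ of $\tilde p$ therefore satisfies
\[
 DU=-i\tilde u\,\delta(y)+i\tilde v\,U*U,\qquad|U|\le C\varepsilon y^{-1/2}.
\]

Take $\varphi:=\min\{\tau,\log^+(\varepsilon/|\tilde u|)\}$ on $[-1,1]$. Then $\|e^\varphi\tilde u\|_2\le3\varepsilon$, while $\int\varphi\to\infty$ as $\tau\to\infty$. Use Lemma~\ref{lem.weight} with $\alpha=1/2$. By \eqref{submult}, $e^h|U*U|\le\pi n_U^2$, so we may take $g=2\pi|\tilde u|n_U^2$. H\"older's inequality gives
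\[
 \|n_U\|_6+\sup_{1/2\le y\le1}(e^h|U|)(0,y)\le C\varepsilon+C\varepsilon\|n_U\|_6^2 ,
\]
and the same holds for $\theta\varphi$ in place of $\varphi$. Fix $r$ so small that Remark~\ref{rem.boot} applies. Then the left-hand side is bounded independently of $\tau$. By \eqref{hbounds}, $U(0,y)=0$ for $1/2\le y\le1$.

Analyticity and \eqref{laplace} now imply that $p(0,z)\equiv0$. By Lemma~\ref{lem.bm}, $u=0$ on $(0,\infty)$. The function $-p(-x,-z)$ solves \eqref{ric} for the potential $u(-x)$, so also $u=0$ on $(-\infty,0)$. This is a contradiction.
\end{proof}

\subsection{The nonlinear Schr\"odinger equation}

Proposition~\ref{prop.conv} presents two further difficulties. The errors $e_j$ restrict the size of the weight, and the derivatives $\partial_y$ cost a factor $\tau$. Both are overcome by working in a time window of length $r$ with $\tau$ proportional to $1/r$.

\begin{proposition}\label{prop.local}
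Assume \eqref{small}, and let $E:=\{t\in I:u(t,0)=u_x(t,0)=0\}$. Then for almost every $t_0\in E$, the function $u(t_0,\cdot)$ vanishes on $(-\frac1{50},\frac1{50})$.
\end{proposition}

\begin{proof}
By the Lebesgue differentiation theorem, almost every $t_0\in E$ has the following properties. It is a density point of $E$, and $m(t_0)<\infty$. The averages of $m^6$ and $\beta^2$ over $|t-t_0|<4r$ stay bounded as $r\to0$, and those of $|u(t,0)|^2$ and $|u_x(t,0)|^2$ tend to $0$. Fix such a point and translate it to $0$.

\emph{Step 1: scaling.} For small $r$, replace $P$, $Q$, $m$, and the Cauchy data by
\[
 r^{1/2}P(rt,ry),\quad rQ(rt,ry),\quad r^{1/2}m(rt),\quad
 r^{1/2}u(rt,0),\quad ru_x(rt,0),
\]
keeping the same letters. The bounds \eqref{apriori} and the equations of Proposition~\ref{prop.conv} are unchanged, with new errors $r^{3/2}e_0(rt,ry)$ and $r^2e_1(rt,ry)$. On $(-4,4)$ we now have $|u|\le m$ and
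\begin{equation}\label{sizes}
 \|m\|_6=O(r^{1/2}),\qquad\|u\|_2+\|u_x\|_2=o(r^{1/2}).
\end{equation}
Put $\tau:=1/(160r)$, and let $\varphi$ be $\tau$ times the indicator function of $\{|t|\le1:rt\in E\}$. For small $r$ we have $\int\varphi\ge\tau\ge1$. The Cauchy data vanish where $\varphi\ne0$, so $e^\varphi u=u$ and $e^\varphi u_x=u_x$. Since $h\le\tau$, the new errors satisfy, by \eqref{err},
\[
 e^h|e_j|\le Cr^{3/2}\beta(rt)\qquad\text{on }\Pi .
\]

\emph{Step 2: the nonlinear terms.} Let $n:=m+n_P+n_Q$, where $\alpha=0$ for $P$ and $\alpha=1/2$ for $Q$. Fix $t$ and $y_0\in(0,4)$, and consider $G(y):=w(y+it)P(t,y)$ on the complex disc $|y-y_0|\le y_0/2$. There $G$ is analytic, and $|G|\le e^\tau n(t)$ by \eqref{apriori}. On the real diameter $|G|\le n(t)$; for $y\ge4$ this follows from $h\le0$. Lemma~\ref{lem.bern} gives $y_0|G'(y_0)|\le C\tau n(t)$. The same argument applies to $Q$. As $|H'|\le2\tau/y$, we obtain on $\Pi$
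\[
 e^h|yP_y|\le C\tau n,\qquad e^h|yQ_y|\le C\tau ny^{-1/2}.
\]
Together with \eqref{euler} and \eqref{submult}, this yields
\begin{align*}
 e^h|\partial_y(P*P)|&\le C\tau n^2,& e^h|Q*Q|&\le\pi n^2,\\
 e^h|\partial_y(P*Q)|&\le C\tau n^2y^{-1/2},& e^h|P*Q|&\le2n^2y^{1/2}.
\end{align*}
Using also $|uv|\le|u|n$, we conclude that $e^h|S_0|\le g$ and $e^h|S_1|\le gy^{-1/2}$ on $\Pi$, where
\[
 g(t):=C\tau(|u|+|u_x|)n^2+Cr^{3/2}\beta(rt).
\]

\emph{Step 3: closing the estimate.} Lemma~\ref{lem.weight}, H\"older's inequality, and \eqref{sizes} give
\[
 \|n\|_6+\bigl(e^h(|P|+|Q|)\bigr)(0,1)\le A+B\|n\|_6^2,
\]
where $A=O(r^{1/2})$ and
\[
 B=C\tau(\|u\|_2+\|u_x\|_2)=o(r^{-1/2}).
\]
All the estimates hold with the same constants when $\varphi$ is replaced by $\theta\varphi$, and for $\theta=0$ we have $n\le3m$. Since $AB\to0$, Remark~\ref{rem.boot} bounds the left-hand side by $2A$ for all small $r$. Moreover, $h(0,1)\ge\tau/40$ by \eqref{hbounds}. In the original variables this says that
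\[
 |P(t_0,r)|+r^{1/2}|Q(t_0,r)|\le Ce^{-1/(6400r)}
\]
for all small $r$. By \eqref{apriori} the bound holds for all $r>0$, with a constant depending on $t_0$.

\emph{Step 4: the inverse problem.} We have $\kappa^2y+1/(6400y)\ge\kappa/40$. Hence \eqref{laplace} and $p_\pm=\kappa\phi_0\pm\phi_1$ give $|p_\pm(t_0,\kappa)|\le Ce^{-\kappa/50}$ for real $\kappa\ge1$. Lemma~\ref{lem.bm} completes the proof.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let $K\subset I\times J$ be a compact rectangle. By Lemma~\ref{lem.reg}, $u$ is locally in $L^\infty_tL^2_x$. Thus there is $d>0$ such that the solutions $d\,u(d^2t,x_0+dx)$ satisfy \eqref{small} on the corresponding time interval for every $x_0$ in the projection of $K$. Let $W$ be the closed set of $(t,x_0)\in K$ such that $u(t,\cdot)$ vanishes within distance $d/50$ of $x_0$. By Proposition~\ref{prop.local}, on each line $x=x_0$, almost every point of $K$ at which the Cauchy data vanish belongs to $W$.

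For almost every $t$ we have $u(t,\cdot)\in H^1_\loc(J)$, so $u_x=0$ almost everywhere on $Z:=\{u=0\}$. By Fubini's theorem, $(Z\cap K)\setminus W$ is a null set. Exhaust $I\times J$ by countably many rectangles $K$. For almost every $t$, the sections at $t$ of all these null sets are null.

Fix such a $t$, and let $O$ be the interior of the zero set of $u(t,\cdot)$. If the zero set has positive measure, then $O$ is nonempty. Let $x\in J$ lie in the closure of $O$, and choose $K$ with $(t,x)$ in its interior. Every neighborhood of $x$ meets $O$ in a set of positive measure, so it contains a point $x_0$ with $(t,x_0)\in W$. It follows that $x\in O$. Thus $O=J$, which proves (i).

For (ii), the first paragraph shows that $u(t,\cdot)$ vanishes near $x_0$ for almost every $t$ in question. Now apply (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.zero}]
On the line, $u\in L^6_\loc$ by the Strichartz estimates. If $u_0\in H^{1/2}$, then $u\in C_tH^{1/2}_x\cap L^4_{t,\loc}L^\infty_x$, so $|u|^2u\in L^1_{t,\loc}H^{1/2}_x$ and local smoothing gives $u_x\in L^2_\loc$ \cite[Chs.~4, 5]{LP}. If $xu_0\in L^2$, then $(x+2it\partial_x)u\in C(\R;L^2)$ \cite{HNT}, so $u_x\in L^2_\loc$ for $t\ne0$. In both cases the result follows from Theorem~\ref{thm.main} and conservation of mass. The same holds for $u_0\in H^1(\T)$.

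It remains to show that an $L^2(\T)$ solution vanishing on a set $Z$ of positive measure lies in $H^1$ at some time, and hence at all times. We adapt an argument of Zygmund \cite{Zy}. Choose $t_0$ and $c>0$ such that the part $Z_r$ of $Z$ in $\Omega_r:=[t_0,t_0+r]\times\T$ has measure at least $cr$ for all small $r$. Suppose that $u(t_0)\notin H^1$, and put
\[
 U_\sigma(t,x):=\frac{u(t,x+\sigma)-u(t,x)}{\|u(t_0,\cdot+\sigma)-u(t_0)\|_2}.
\]
The denominator divided by $|\sigma|$ tends to infinity as $\sigma\to0$, so $U_\sigma(t_0)\to0$ in $H^{-1}$. Let $U_\sigma^0$ be the free solution with the same data at $t_0$. We have
\[
 |LU_\sigma|\le C\bigl(|u|^2+|u(\cdot,\cdot+\sigma)|^2\bigr)|U_\sigma| .
\]
On bounded time intervals, the free flow maps $L^2(\T)$ to $L^4$, and $L^{-1}$ maps $L^{4/3}$ to $L^4\cap L^\infty_tL^2_x$ \cite{Bou}. Hence for small $r$
\[
 \|U_\sigma\|_{L^4(\Omega_r)}\le C,\qquad
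 \|U_\sigma-U^0_\sigma\|_{L^2(\Omega_r)}\le Cr^{1/2}\|u\|^2_{L^4(\Omega_r)}=o(r^{1/2}).
\]
The functions $|U^0_\sigma|^2$ are bounded in $L^2(\T^2)$. Each of their nonconstant Fourier coefficients is zero or a single product of two Fourier coefficients of the data. Thus they converge weakly to $1/2\pi$. For a fixed small $r$ we get $\liminf_{\sigma\to0}\|U_\sigma\|_{L^2(Z_r)}>0$. But $U_\sigma$ vanishes on $Z_r$ outside a set whose measure tends to $0$. This contradicts the $L^4$ bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.obs}]
Otherwise there are nonzero solutions $u_n$ with $\|u_n(0)\|_{H^1}\le M$ and $\|u_n\|_{L^2(Z)}=o(\|u_n(0)\|_2)$. They are bounded in $L^\infty_tH^1_x$ by the conservation laws. By Rellich's theorem and Gronwall's inequality, a subsequence converges in $C([0,T];L^2)$ to a solution that vanishes on $Z$. This solution is zero by Corollary~\ref{cor.zero}. By interpolation $u_n\to0$ uniformly, and so
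\[
 \sup_{0\le t\le T}\|u_n(t)-e^{it\partial_x^2}u_n(0)\|_2=o(\|u_n(0)\|_2).
\]
This contradicts the linear inequality $\|f\|_2\le C_Z\|e^{it\partial_x^2}f\|_{L^2(Z)}$ proved in \cite{BZ,NWX}.
\end{proof}

\section{Smooth Time-Dependent Potentials}\label{sec.ex}

We first construct a function $\psi$ that vanishes on $E\times[-1,1]$, using a very small force applied during very short time intervals. In each of these intervals we then add a free wave that is much larger than the force. The force divided by the sum will be a smooth potential.

Let $N$ be a large integer. All constants in this section are independent of $N$ and of $n\ge N$. Put
\[
 \ell_n:=2^{-3^n},\qquad\delta_n:=2^{-n-1}\ell_{n+1},\qquad
 J_n:=[-1-\tfrac1n,1+\tfrac1n],
\]
\[
 G_n:=\{t\in[0,\ell_N]:\dist(t,\ell_k\Z)\ge(2^{1-k}-2^{-n})\ell_k\text{ for }N\le k\le n\}.
\]
The compact set $E:=\bigcap G_n$ has measure at least $(1-2^{3-N})\ell_N>0$. The $2^{-n-1}\ell_n$-neighborhood of $G_{n+1}$ lies in $G_n$, and $\dist(G_{n+1},\ell_{n+1}\Z)\ge\delta_n$. We call a sequence of functions \emph{negligible} on given sets if there each of their derivatives, including that of order zero, is $O(\ell_n^j)$ for every $j$.

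Choose the following smooth functions.
\begin{itemize}
\item $\theta_n(t)$ equals $1$ near $G_{n+1}$, is supported within $2^{-n-2}\ell_n$ of $G_{n+1}$, and satisfies $|\theta_n^{(j)}|\le C_j(2^n/\ell_n)^j$.
\item $\chi_n(x)$ equals $1$ near $J_{n+1}$, is supported in $J_n$, and satisfies $\|\chi_n\|_{C^m}\le e^{C(n+m)^2}$. Rescaled Gevrey cutoffs have this property.
\item $K_n(t)\ge0$ has period $\ell_{n+1}$ and mean $1$, is supported within $\delta_n/4$ of $\ell_{n+1}\Z$, and satisfies $|K_n^{(j)}|\le C_j2^n\delta_n^{-j}$.
\end{itemize}
Fix a compactly supported Gevrey function that vanishes for $|x|\le2$ and equals $1$ for $3\le|x|\le4$. Let $\psi_N$ be the free solution with these data at $t=0$, and define
\[
 g_n:=-L(\theta_n\chi_n\psi_n),\qquad f_n:=K_ng_n,\qquad
 \psi_{n+1}:=\psi_n+L^{-1}f_n .
\]

\begin{lemma}\label{lem.force}
The functions $\psi_n$ are negligible on $G_n\times J_n$, and the $f_n$ are negligible on $\R^2$.
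\end{lemma}

\begin{proof}
The supports of the $K_k$ show that $L\psi_n=0$ near $G_n\times\R$. Hence $L^jg_n$ is a linear combination of the derivatives $\partial_x^k\psi_n$, $k\le j+1$, with coefficients involving at most $j+1$ derivatives of $\theta_n$ and $2j+2$ derivatives of $\chi_n$. Write $\|\cdot\|_{(m)}$ for the norm of $C([0,\ell_N];H^m)$. The case $j=0$ gives
\[
 \|\psi_{n+1}\|_{(m)}\le\ell_n^{-1}e^{C(n+m)^2}\|\psi_n\|_{(m+1)} .
\]
Since $\prod_{k<n}\ell_k^{-1}\le\ell_n^{-1/2}$, iteration yields $\|\psi_n\|_{(m)}\le\ell_n^{-1/2}e^{C(n+m)^3}\le C_m\ell_n^{-1}$. Consequently
\begin{equation}\label{crude}
 \|L^jg_n\|_{(m)}\le C_{j,m}\ell_n^{-j-3}.
\end{equation}

Let $K^{[0]}:=K_n-1$, and let $K^{[j]}$ be the periodic primitive of $K^{[j-1]}$ with mean zero. For $j\ge1$ we have $|K^{[j]}|\le2\ell_{n+1}^j=2\ell_n^{3j}$ and, for smooth compactly supported $g$ vanishing at $t=0$,
\[
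 L^{-1}(K^{[j-1]}g)=-iK^{[j]}g+iL^{-1}(K^{[j]}Lg).
\]
Apply this identity $j$ times in the formula
\[
 \psi_{n+1}=(1-\theta_n\chi_n)\psi_n+L^{-1}(K^{[0]}g_n).
\]
Near $G_{n+1}\times J_{n+1}$ we have $\theta_n\chi_n=1$ and $g_n=0$. Therefore $\psi_{n+1}$ coincides there with $i^jL^{-1}(K^{[j]}L^jg_n)$, whose $(m)$-norm is at most $C_{j,m}\ell_n^{2j-3}$ by \eqref{crude}. This bounds the $x$-derivatives of $\psi_{n+1}$, and the equation $L\psi_{n+1}=0$ bounds the remaining ones.

For $n=N$ the assertion follows from Taylor's formula in $t$, since all derivatives of $\psi_N$ vanish on $\{0\}\times J_N$. Finally, $f_n$ is supported in $G_n\times J_n$, and each derivative of $K_n$, $\theta_n$, and $\chi_n$ is bounded by a power of $\ell_n^{-1}$. Hence $f_n$ is negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.ex}]
By Lemma~\ref{lem.force}, $f:=\sum f_n$ belongs to $C_0^\infty(\R^2)$. Put $\psi:=\psi_N+L^{-1}f$. The differences $\psi-\psi_n$ are negligible, so $\psi$ is negligible on $G_n\times J_n$. In particular, $\psi=0$ on $E\times[-1,1]$.

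Choose $C(j)$ so that the derivatives of order at most $j$ of $\psi$ and $f_n$ are bounded by $C(j)\ell_n^{3j}$ on $G_n\times J_n$. Let $j_n$ be the largest $j\le n$ with $C(j)\le\ell_n^{-j}$, and set $A_n:=\ell_n^{j_n}$. Then $j_n\to\infty$, so $A_n$, $f_n/A_n$, and $\psi/A_n$ are all negligible on $G_n\times J_n$.

For each $t_*\in\ell_{n+1}\Z$ within $\delta_n/4$ of the support of $\theta_n$, call $(t_*-\delta_n,t_*+\delta_n)$ a \emph{gap of order $n$}. It lies in $G_n\setminus G_{n+1}$. The gaps are therefore disjoint from $E$ and from each other. Let $\zeta\in C_0^\infty(-4,4)$ equal $1$ on $[-3,3]$, let $\Phi_\delta$ be the free wave of Lemma~\ref{lem.pulse}, and set
\[
 u(t,x):=\psi(t,x)+\sum_{n}\sum_{t_*}A_n\zeta(x)\Phi_{\delta_n}(t-t_*,x).
\]
Each added term is supported in its own gap and is negligible. Hence $u$ has the stated regularity and vanishes on $E\times[-1,1]$. For large $N$,
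\begin{equation}\label{lower}
 |u|\ge1/2\qquad\text{for }0\le t\le\ell_N,\quad3\le|x|\le4 .
\end{equation}
Outside $[0,\ell_N]$ the evolution is free, so $u(t,\cdot)\not\equiv0$ for every $t$.

Outside the gaps $Lu=0$. In a gap of order $n$,
\[
 Lu=f_n+A_n[L,\zeta]\Phi_{\delta_n}(t-t_*,x).
\]
The second term is negligible and is supported where \eqref{lower} holds, so its quotient by $u$ is smooth and negligible. The first is supported where $|t-t_*|\le\delta_n/4$ and $x\in J_n$. There $u/A_n=\Phi_{\delta_n}+\psi/A_n$ has modulus at least $1/4$ for large $N$, and each of its derivatives is bounded by a power of $\ell_n^{-1}$. Hence $f_n/u=(f_n/A_n)/(u/A_n)$ is also smooth and negligible.

Extend these quotients by zero, and let $V$ be their sum over all gaps. Then $V\in C_0^\infty(\R^2)$, $Lu=Vu$, and $\|V\|_{C^k}\le C_k\ell_N$. It remains to take $N$ large.
\end{proof}

\appendix
\section{Two Auxiliary Lemmas}

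The first lemma is a standard consequence of Bernstein's inequality.

\begin{lemma}\label{lem.bern}
Let $\tau\ge1$, and let $G$ be analytic in the unit disc with $|G|\le e^\tau$. If $|G|\le1$ on $(-1,1)$, then $|G'(0)|\le12\tau$.
\end{lemma}

\begin{proof}
Let $T$ be the Taylor polynomial of $G$ of degree $k=\lceil2\tau\rceil$. On $[-\frac12,\frac12]$ we have $|G-T|\le e^\tau2^{-k}\le1$, so $|T|\le2$ there. Bernstein's inequality gives $|G'(0)|=|T'(0)|\le4k$.
\end{proof}

The second is a modulated form of Tychonoff's classical construction.

\begin{lemma}\label{lem.pulse}
For small $\delta>0$ there is a smooth solution $\Phi_\delta$ of $L\Phi_\delta=0$ on $\R^2$ that vanishes for $|t|\ge\delta/2$ and has the following properties for $|x|\le4$. It satisfies $|\Phi_\delta|\ge1/2$ when $|t|\le\delta/4$, and each of its derivatives is bounded by a fixed power of $1/\delta$.
\end{lemma}

\begin{proof}
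Take a Gevrey function $\gamma(t)=\int\hat\gamma(\sigma)e^{-i\sigma t}d\sigma$, supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$, with $|\hat\gamma(\sigma)|\le Ce^{-|\sigma|^{2/3}}$. Put $\omega:=\delta^{-5}$ and $\nu:=\omega+\sigma/\delta$, and define
\[
 Y(x,\nu):=\cos(x\sqrt\nu)+i\sqrt\omega\,\frac{\sin(x\sqrt\nu)}{\sqrt\nu},\qquad
 \Phi_\delta:=\int\hat\gamma(\sigma)Y(x,\nu)e^{-i\nu t}\,d\sigma .
\]
Clearly $L\Phi_\delta=0$. The function $Y=\sum c_j(x)\nu^j$ is entire in $\nu$, and $\sum|c_j(x)||\nu|^j\le(1+\sqrt\omega|x|)e^{|x|\sqrt{|\nu|}}$. Integration term by term gives
\[
 \Phi_\delta=\sum_jc_j(x)(i\partial_t)^j\bigl[\gamma(t/\delta)e^{-i\omega t}\bigr],
\]
which proves the support property.

Now let $|x|\le4$. If $|\sigma|\le\delta^{-4}/2$, then $|\nu-\omega|\le\omega/2$ and $Y=e^{ix\sqrt\omega}+O(|\sigma|\delta^{3/2})$. Otherwise both $\sqrt\omega$ and $\sqrt{|\nu|}$ are at most $2|\sigma|^{5/8}$. Since $5/8<2/3$, we obtain
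\[
 \Phi_\delta=\gamma(t/\delta)e^{i(x\sqrt\omega-\omega t)}+O(\delta^{3/2}).
\]
The same splitting, after differentiation under the integral sign, bounds the derivatives.
\end{proof}

\end{document}
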